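\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\dR}{\mathrm{dR}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remarks}[subsubsection]{Remarks}
\newtheorem{void}[subsubsection]{}

\begin{document}

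\title{Unlikely Intersections in Families of Drinfeld Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zilber--Pink conjecture for products of Drinfeld modular varieties and of universal Drinfeld modules, for subvarieties of any dimension and in every characteristic $p$. When the ratio of two of the ranks is a non-trivial power of $p$, the class of special subvarieties has to be enlarged by Frobenius twists.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $k$ of order $q$ and characteristic $p$, an element $\theta$ transcendental over $k$, and positive integers $r_1,\dots,r_n$. Put $F=k(t)$. A \emph{tuple} over a field $K\supset k(\theta)$ is a sequence $x=(\phi_i,P_i)_{i\le n}$, where $\phi_i$ is a Drinfeld $k[t]$-module over $K$ of rank $r_i$ and characteristic $t\mapsto\theta$, and $P_i\in\phi_i(K)$. Over an algebraic closure $\bar K$ the indices fall into isogeny classes. To a class $I$ and any $j\in I$ one attaches
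\begin{enumerate}
\item[i.] the field $E_I=\End(\phi_j)\otimes_{k[t]}F$;
\item[ii.] the integer $n_I=r_j/[E_I:F]$;
\item[iii.] the dimension $\rho_I$ of the $E_I$-subspace of $\phi_j(\bar K)\otimes_{k[t]}F$ spanned by the images under isogenies of the $P_i$ with $i\in I$.
\end{enumerate}
The number
\[ \delta(x)=\sum_I\,(n_I-1+\rho_I) \]
is the least dimension of a special subvariety through $x$ in the moduli space of tuples. The conjecture of Zilber \cite{Zilber} and Pink \cite{Pink05}, carried over to this setting, concerns the loci in an algebraic family where $\delta$ drops by more than the codimension. It predicts that only finitely many of them are maximal.

Most earlier work is about special points. Scanlon \cite{Scanlon} proved the Manin--Mumford statement for powers of a Drinfeld module. The Andr\'e--Oort statement is due to Breuer for products of modular curves with $q$ odd \cite{Breuer05} and for curves in Drinfeld modular varieties \cite{Breuer12}, and to Hubschmid \cite{Hubschmid} for points with separable reflex fields. Beyond this, Ghioca and Hsia \cite{GH} treat simultaneous torsion in certain one-parameter families, and Brownawell and Masser \cite{BM} treat curves in the cube of the Carlitz module. Binyamini, Novikov and Saettone have recently set up the Pila--Zannier strategy for Drinfeld modules \cite{BNS1} and proved Ax--Schanuel for the Drinfeld $j$-function \cite{BNS2}. They name Zilber--Pink for powers of the modular curve as a goal that calls for further height estimates. (In characteristic zero see the recent preprints \cite{OAI1,OAI2}, which are not used here.)

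We prove the conjecture for all families of tuples, provided that no ratio $r_i/r_j$ is a non-trivial power of $p$. This covers every Drinfeld modular variety and all its powers. For the remaining ranks the statement needs a correction, and we prove it in corrected form (\S\ref{sec:opt}).

The proof uses no point counting. We work over $k$, where it is enough to bound the degree of an exceptional subvariety $Z$. There are two main steps:
\begin{enumerate}
\item[i.] the isogenies and relations that appear on $Z$ span a space of degree $O(\log\deg Z)$ in $t$ (\S\ref{sec:heights});
\item[ii.] an auxiliary linear form then shows that these take only a few values under the Galois group of a larger subvariety of degree $(\deg Z)^{o(1)}$ (\S\ref{sec:fin}).
\end{enumerate}
The first step is an estimate of the kind proved for isogenies by David and Denis \cite{DD}. Both steps adapt devices from the criterion of Anderson, Brownawell and Papanikolas \cite{ABP}: bounding an auxiliary function through its Frobenius equation, and making it vanish at many Frobenius twists of $\theta$. The second step contradicts a lower bound for the Galois group, which we derive from a theorem of Pink (\S\ref{sec:mot} and \S\ref{sec:gal}).

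\subsection{Notation}
We write $\tau$ for the map that raises coefficients to the $q$-th power and fixes $t$. The degree of a matrix over $K(t)$ is the largest order of pole of an entry at $t=\infty$. A vector over $K[t]$ is \emph{primitive} if its entries are coprime. Varieties are integral and subvarieties are closed. The letter $c$ denotes positive constants that depend only on the family under consideration and may change from line to line.

\section{Optimal Subvarieties}\label{sec:opt}

\subsection{The Main Theorem}

Let $C\supset k(\theta)$ be algebraically closed. Let $V$ be a variety over $C$ carrying Drinfeld modules $\phi_i$ of rank $r_i$ with sections $P_i$. For a subvariety $Z$ let $\delta(Z)$ be the value of $\delta$ at its generic point. We use the terminology of Habegger and Pila \cite{HP}.

\begin{definition}
The \emph{defect} of $Z$ is $\delta(Z)-\dim Z$. We call $Z$ \emph{optimal} if every strictly larger subvariety of $V$ has strictly larger defect. The ranks are \emph{balanced} if no ratio $r_i/r_j$ is one of $p,p^2,p^3,\dots$
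\end{definition}

\begin{theorem}\label{main}
If the ranks are balanced then $V$ has only finitely many optimal subvarieties.
\end{theorem}

\begin{void}
Given $(\phi,P)$ of rank $r$ over a perfect field, define a pair $(\phi^\sharp,P^\sharp)$ of rank $pr$ as follows: $\phi^\sharp_t$ is obtained from $\phi_{t^p}$ by taking the $p$-th root of each coefficient, and $P^\sharp=P^{1/p}$. Let $x^\sharp$ be the tuple obtained from $x$ by applying this operation to each member just often enough to make all ranks divisible by the same power of $p$. The roots exist on a finite purely inseparable cover of $V$, which is homeomorphic to $V$. So the Theorem gives:
\end{void}

\begin{corollary}
For arbitrary ranks, Theorem \ref{main} holds with $\delta(x)$ replaced by $\delta(x^\sharp)$.\qed
\end{corollary}

\begin{example}
Some correction is needed (compare \cite{BNS1}). Let $\phi_1$ be the Carlitz module and $\phi_2=\phi_1^\sharp$, which has complex multiplication by $F^{1/p}$. On the line with coordinate $u$ put $P_1=u^p$ and $P_2=u$. The line has defect $1$. The infinitely many points where $P_1$, and hence $P_2$, is torsion have defect $0$ and are optimal.
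\end{example}

\subsection{Special Subvarieties}

\begin{void}
Let $\mathbf{E}$ be a component over $C$ of the product of the universal Drinfeld modules of ranks $r_i$, with some level structures. We recall its special subvarieties (\emph{cf.} \cite{Breuer12}). Partition the indices. For each block $I$ let $\psi$ run through a modular variety of rank $n_I$ for the maximal order of an imaginary extension $E_I/F$, with level structure, and let $\rho_I$ points run freely through $\psi$. For $i\in I$ let $\phi_i$ be the quotient of $\psi$ by a prescribed finite submodule. Let $P_i$ be the image of a prescribed combination of the free points and of torsion points, these combinations being of rank $\rho_I$. The components of the resulting locus are \emph{special}.

They have dimension $\sum(n_I-1+\rho_I)$, which bounds $\delta$ on them. Every Drinfeld module is isogenous to one whose endomorphism ring is a maximal order. Hence $\delta(Z)$ is the least dimension of a special subvariety containing $Z$. Setting all $P_i=0$ gives the same notions for a product of Drinfeld modular varieties.

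For $V\subset\mathbf{E}$ and $\Sigma$ special, a component of $V\cap\Sigma$ is \emph{atypical} if its dimension exceeds $\dim V+\dim\Sigma-\dim\mathbf{E}$.
\end{void}

\begin{corollary}[``Zilber--Pink'']\label{zp}
Let $\mathbf{E}$ be a component of a product of Drinfeld modular varieties, or of universal Drinfeld modules, of balanced ranks. Let $V\subset\mathbf{E}$ be contained in no proper special subvariety. Then $V$ has only finitely many maximal atypical subvarieties. In particular, the points of $V$ that lie on a special subvariety of codimension greater than $\dim V$ are not Zariski dense in $V$.
\end{corollary}

\begin{remarks}
Special points have defect $0$, so the Theorem also contains the Andr\'e--Oort statement, with no separability hypothesis.

Nothing is lost by taking $k[t]$ as coefficient ring. Drinfeld $A$-modules with the same generic characteristic have the same homomorphisms over $A$ as over a subring $k[t]\subset A$, so restriction does not change $\delta$.
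\end{remarks}

\begin{proof}[Proof of the Corollary]
An atypical $Z$ has smaller defect than $V$. Choose $Z^*\supset Z$ maximal among the subvarieties of $V$ with defect at most that of $Z$. Then $Z^*\ne V$ is optimal. It is therefore a component of $V\cap\Sigma$ with $\Sigma$ special of dimension $\delta(Z^*)$, and it is atypical.
\end{proof}

\subsection{Descent to the Finite Field}

\begin{void}\label{setS}
From now on $S\subset\mathbf{A}^g_k$ is an affine variety over $k$ that carries a family of tuples. We assume that its coordinates include a non-constant function $\theta$, the coefficients of the $\phi_{i,t}$, the inverses of the leading coefficients, and the $P_i$. We only consider subvarieties of $S$ on which $\theta$ is non-constant, and define defect and optimality as before.
\end{void}

\begin{theorem}\label{finite}
If the ranks are balanced then $S$ has only finitely many optimal subvarieties.
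\end{theorem}

This will be proved in \S\ref{sec:fin}.

\begin{proof}[Deduction of Theorem \ref{main}]
Covering $V$ by finitely many open sets, we may assume that it is affine and that the line bundles underlying the $\phi_i$ are trivial. Then $V=S\times_BC$, where $S$ is as above and $B$ is a model of a finitely generated subfield of $C$ containing $\theta$.

Let $Z\subset V$ be optimal and let $Z_0$ be the closure of its image in $S$. If $X\supset Z_0$ is a subvariety of $S$, then each component of $X\times_BC$ has dimension $\dim X-\dim B$ and the same $\delta$ as $X$. Taking $X=Z_0$ shows that $Z$ is a component of $Z_0\times_BC$. Taking larger $X$ shows that $Z_0$ is optimal.
\end{proof}

\section{The {\it t}-Motive of a Tuple}\label{sec:mot}

\subsection{Definitions}

\begin{void}
A \emph{$t$-motive} over $K$ is a free $K[t]$-module $N$ of finite rank with an operator $\sigma$ on $N(t)=N\otimes K(t)$ of the form $\sigma(v)=\Theta\tau(v)$, where $\Theta$ is invertible over $K[t,(t-\theta)^{-1}]$. A subspace $W\subset N(t)$ is \emph{stable} if $\sigma(W)\subset W$. In that case $W\cap N$ is again a $t$-motive.

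The \emph{Pl\"ucker vector} $w$ of a subspace $W$ is a generator of the top exterior power of $W\cap N$. It is primitive, and we put $\deg W=\deg w$.

The de Rham realisation is $N_\dR=\tau^*N/(t-\theta)\tau^*N$. In coordinates, a homomorphism with matrix $s$ acts on it by $\tau(s)(\theta)$, and the subspace $W_\dR$ has Pl\"ucker vector $\tau(w)(\theta)$.
\end{void}

\begin{void}\label{relations}
Let $x$ be a tuple. The $t$-motive $M_i$ of $\phi_i$ is the $K[t,\sigma]$-module with one generator $m_i$ and the relation $(t-\phi_{i,t}(\sigma))m_i=0$. On the basis $m_i,\dots,\sigma^{r_i-1}m_i$ the matrix $\Phi_i$ of $\sigma$ is polynomial, with determinant $t-\theta$ up to a unit. We have $\Hom(M_j,M_i)=\Hom(\phi_i,\phi_j)$ \cite{Anderson}.

Put $M=\bigoplus M_i$ and $\1=K[t]e$ with $\sigma e=e$. Let
\[ 0\to\1\to\tilde M\to M\to0 \]
be the extension defined by $(t-\phi_{i,t}(\sigma))m_i=P_ie$.

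The operator $t-\phi_{j,t}(\sigma)$ is injective on $\1$, and $\sum a_it^ie\mapsto\sum\phi_{j,t^i}(a_i)$ identifies its cokernel with $\phi_j(K)$. So the homomorphism $M_j\to M$ given by maps $f_i:\phi_i\to\phi_j$ lifts to $\tilde M$ if and only if $\sum f_i(P_i)=0$, and the lift is unique. We call these lifts \emph{relations}. For $j\in I$ the relations over $\bar K$ span an $E_I$-subspace of codimension $\rho_I$ in $\Hom(M_j,M)\otimes F\cong E_I^{|I|}$.
\end{void}

\begin{void}
Put $M'=M\oplus\tilde M$. Let $\Phi$ and $\Phi'$ be the matrices of $\sigma$ on $M$ and $M'$, and put
\[ A_h=\Phi\,\tau(\Phi)\cdots\tau^{h-1}(\Phi),\qquad A'_h=\Phi'\tau(\Phi')\cdots\tau^{h-1}(\Phi'). \]
Let $N$ be the module of $K[t]$-linear maps $s:M\to M'$ whose blocks from $M_j$ to either copy of $M_i$ vanish whenever $r_i\ne r_j$. It is a $t$-motive under $\sigma(s)=\Phi'\tau(s)\Phi^{-1}$. Its invariants are the homomorphisms $M\to M'$, which are made up of the endomorphisms of $M$ and the relations.
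\end{void}

\subsection{Invariants}

\begin{lemma}\label{bounded}
For all $s\in N(t)$ and $h\ge0$ we have $\deg\sigma^h(s)\le\deg s+c$.
\end{lemma}

\begin{proof}
A product of $r_i$ consecutive twists of $\Phi_i$ lies in $t\GL_{r_i}(K[[t^{-1}]])$; this is the purity of $M_i$. So the $i$-th block of $A_h$ has degree at most $h/r_i+c$, and its inverse has degree at most $-h/r_i+c$. In the row of $A'_h$ that belongs to $e$, the $i$-th block is a sum of constant rows times shorter such products. It too has degree at most $h/r_i+c$. Now use $\sigma^h(s)=A'_h\tau^h(s)A_h^{-1}$ and the definition of $N$.
\end{proof}

The next Lemma says that certain sub-motives are Artin $t$-motives in the sense of \cite[\S4]{Taelman}. As there, the tool is Lang's theorem \cite{Lang}.

\begin{lemma}\label{artin}
Let $K$ be algebraically closed and let $W$ be a stable subspace of $N(t)^a$. If $\sigma(W\cap N^a)\subset N^a$, then $W$ is spanned by invariants in $N^a$.
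\end{lemma}

\begin{proof}
The $w\in W\cap N^a$ with $\deg\sigma^h(w)\le B$ for all $h\geq0$ form a finite-dimensional $K$-vector space on which $\sigma$ is injective, hence bijective. By Lang's theorem it has an invariant basis. By Lemma \ref{bounded} these spaces exhaust $W\cap N^a$ as $B$ grows.
\end{proof}

Call an invertible matrix over $\bar K(t)$ \emph{good} at a point if both it and its inverse are regular there.

\begin{lemma}\label{good}
Let $f\Theta_1=\Theta_2\tau(f)$ with all matrices invertible over $\bar K(t)$. If $\Theta_1$ and $\Theta_2$ are good at $\theta^{q^i}$ for all integers $i\ne0$, then $f$ is good at $\theta^{q^i}$ for all integers $i$. In particular, if $\Theta_2$ is good at $\theta$ then so is $\Theta_1$.
\end{lemma}

\begin{proof}
For $i\ne0$ the equation shows that $f$ is good at $\theta^{q^i}$ if and only if it is good at $\theta^{q^{i-1}}$. These points are distinct, so $f$ is good at them for $|i|$ large.
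\end{proof}

\begin{lemma}\label{field}
All homomorphisms $M\to M'$ over $\bar K$ are defined over a Galois extension $K_1/K$ of degree at most $c$.
\end{lemma}

\begin{proof}
They are determined by homomorphisms of Drinfeld modules, and those are defined over the separable closure. The Galois group acts on $E_i=\End(\phi_i)\otimes F$ through at most $r_i$ automorphisms. The subgroup that fixes all $E_i$ acts on each line $\Hom(\phi_j,\phi_i)\otimes F$ through roots of unity of $E_i$. There are fewer than $q^{r_i}$ of these.
\end{proof}

\begin{definition}
$T=T(x)\subset N(t)$ is the stable subspace that is spanned, over $\bar K(t)$, by the homomorphisms $M\to M'$.
\end{definition}

It is defined over $K$ by Galois descent. Lemma \ref{good}, applied to a basis of homomorphisms written on a basis of $T\cap N$, shows that $T_\dR$ is spanned by their realisations.

\subsection{The Period Space}

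\begin{void}
Write $H_i=(M_i)_\dR$, so that $\tilde M_\dR=Ke\oplus\bigoplus H_i$. Let $\cP$ be the variety of sequences $\omega=(\omega_i)$ of lines $\omega_i\subset Ke\oplus H_i$ different from $Ke$. Let $\ell_i$ be the image of $\omega_i$ in $H_i$, and put
\[ \ell(\omega)=\bigoplus\ell_i\subset M_\dR,\qquad \ell'(\omega)=\ell(\omega)\oplus\sum\omega_i\subset M'_\dR. \]
There is a unique point $\omega_x$ with $\ell(\omega_x)=\ker\Phi(\theta)$ and $\ell'(\omega_x)=\ker\Phi'(\theta)$.

Let $\GG$ be the group of automorphisms of $\tilde M_\dR$ that fix $e$ and preserve each $Ke\oplus H_i$. It acts on $\cP$, $M_\dR$, $M'_\dR$ and $N_\dR$. Finally put
\[ \cP(x)=\{\omega\in\cP:\ T_\dR\text{ maps }\ell(\omega)\text{ into }\ell'(\omega)\}. \]
Every homomorphism satisfies $s\Phi=\Phi'\tau(s)$, so $\omega_x\in\cP(x)$.
\end{void}

\begin{lemma}\label{period}
$\dim\cP(x)=\delta(x)$.
\end{lemma}

\begin{proof}
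Work over $\bar K$ and fix $j\in I$. The space $H_j$ is free of rank $n_I$ over $E_I\otimes_F\bar K$, by the comparison isomorphism recalled in \ref{tannaka}. Like every finite extension of $k(t)$, the field $E_I$ is a simple extension. So each of the finitely many eigenspaces of $E_I$ in $H_j$ has dimension $n_I$.

Stability of $\ell(\omega)$ under $\End(M)$ means that $\ell_j$ lies in one of these eigenspaces, and that the $\ell_i$ with $i\in I$ are its images under isogenies. This gives $n_I-1$ parameters.

Given $\ell_i$, the line $\omega_i$ is the graph of a linear form on $\ell_i$. As $E_I$ acts on $\ell_j$ through a field embedding, an $E_I$-basis of the relations imposes $|I|-\rho_I$ independent affine conditions on these forms. They imply the conditions for all relations, and leave $\rho_I$ parameters.
\end{proof}

\section{The Galois Group of a Tuple}\label{sec:gal}

\subsection{Known Results}

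\begin{void}\label{tannaka}
Let $\mathbf{C}_\infty$ be the completed algebraic closure of $k((\theta^{-1}))$. It is an $F$-algebra through $t\mapsto\theta$, and every finitely generated extension of $k(\theta)$ embeds in it. We use the following facts (\cite{Anderson}, \cite{Papanikolas}, \cite{Taelman}; all of them are in \cite{HJ}).
\begin{itemize}
\item The uniformisable $t$-motives over $\mathbf{C}_\infty$, up to isogeny, form a neutral Tannakian category over $F$ with fibre functor $H_B$. It is closed under sub-quotients and extensions, and contains the motives of Drinfeld modules.
\item The Galois group of an object is a smooth affine group over $F$.
\item There are isomorphisms of tensor functors from $H_B\otimes_F\mathbf{C}_\infty$ to the de Rham realisation, and from $H_B\otimes_Fk((t))$ to the $t$-adic realisation.
\item Tensor products, duals and sub-quotients of pure objects are pure, of the expected weights.
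\end{itemize}
\end{void}

\begin{theorem}[Pink {\cite[Thm 0.2]{Pink97}}]\label{pink}
Let $\phi$ be a Drinfeld module of generic characteristic over a finitely generated field, with all its endomorphisms defined over that field. Then the image of Galois on the $t$-adic Tate module is open in the centraliser of $\End(\phi)$.\qed
\end{theorem}

\subsection{The Orbit of $\omega_x$}

Let $x$ be a tuple over $\mathbf{C}_\infty$ and let $\Gamma$ be the Galois group of $\tilde M$. By comparison, $\Gamma(\mathbf{C}_\infty)$ is a subgroup of $\GG$. It preserves $W_\dR$ for every stable subspace $W$ of a tensor construction on $N$.

\begin{proposition}\label{orbit}
If the ranks are balanced, the orbit $\Gamma(\mathbf{C}_\infty)\omega_x$ has dimension at least $\delta(x)$.
\end{proposition}

The proof follows Ribet's treatment of products and of Kummer theory \cite{Ribet76,Ribet79}. Frobenius twists have to be excluded on the way, as in \cite{BNS1,BNS2} for rank two.

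\begin{proof}
Put $V_i=H_B(M_i)$, $V=\bigoplus V_i$ and $E_i=\End(M_i)\otimes F$.

\emph{One factor.} The image of $\Gamma$ in $\GL(V_i)$ is the stabiliser of a line in a tensor construction. The corresponding sub-motive is defined over a finitely generated field, so its $t$-adic realisation is stable under Galois. By Theorem \ref{pink} the image is therefore the whole centraliser of $E_i$. In particular $V_i$ is irreducible.

\emph{The pure part.} Choose one index $i$ in each class with $n_I\ge2$. Let $\iota_i:E_i\to\mathbf{C}_\infty$ give the action on the line $\ell_i$ of $\omega_x$, and let $H_i^0\subset H_i$ be the $\iota_i$-eigenspace. As a representation of $\Gamma$ it is $V_i\otimes_{E_i}\mathbf{C}_\infty$.

\emph{Claim:} $\Gamma(\mathbf{C}_\infty)$ surjects onto $\prod\PGL(H_i^0)$.

The factors are non-abelian simple groups, so it suffices to treat two of them, say with indices $1$ and $2$. If the Claim fails, the image is the graph of an abstract isomorphism, by Goursat's lemma. It is then a simple algebraic group with bijective isogenies to both factors, and these have a common size $m\ge2$. In type $A$, an isogeny onto an adjoint group is the central one followed by a power of Frobenius and an isomorphism. After exchanging the indices if necessary, the first projective representation is thus the $p^a$-th Frobenius twist of the second, up to an automorphism of $\PGL_m$.

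All this is defined over a finite extension $E\subset\mathbf{C}_\infty$ of $F$ containing both $\iota_i(E_i)$. Put $U_i=V_i\otimes_{E_i}E$. As $\Gamma$ is smooth, there is a character $\chi$ of $\Gamma_E$ with
\begin{equation}\label{twist}
U_1\cong\chi\otimes U_2^{[p^a]},\qquad\text{or}\qquad m\ge3\ \text{ and }\ U_1\cong\chi\otimes\big(U_2^{[p^a]}\big)^\vee .
\end{equation}
Here the Frobenius twist $U_2^{[p^a]}$ is the image of the symmetric tensors in the $p^a$-th symmetric power over $E$.

A representation of $\Gamma_E$ is a $t$-motive $L$ up to isogeny with an action of $E$. Let $\cO$ be the local ring of $\mathbf{C}_\infty[t]$ at $\theta$. Then $\cO L$ and $\cO\sigma(L)$ are lattices over the regular one-dimensional ring $E\otimes_F\cO$, whose maximal ideals correspond to the $F$-embeddings $\iota:E\to\mathbf{C}_\infty$. Their elementary divisors at $\iota$ form the \emph{type} of $L$ at $\iota$. Both lattices are exact tensor functors of $L$. So dualising negates the type, Frobenius twisting multiplies it by $p^a$, and tensoring with $\chi$ adds one integer to all its entries.

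Over $E_i$ the type of $M_i$ is $(1,0,\dots,0)$ at $\iota_i$ and zero elsewhere. Hence $U_i$ has types $(e_i(\iota),0,\dots,0)$ with $e_i(\iota)\ge0$ and $\sum_\iota e_i(\iota)=[E:E_i]$. The second case of (\ref{twist}) is impossible: where $e_1(\iota)>0$, the largest entry occurs once on the left and at least twice on the right. In the first case $\chi$ has type zero everywhere and $e_1=p^ae_2$. Summing over $\iota$ gives $r_2=p^ar_1$. The ranks are balanced, so $a=0$ and $r_1=r_2$.

Now $\chi\subset\Hom_E(U_2,U_1)$ is a non-zero sub-motive of a sum of copies of the internal hom from $M_2$ to $M_1$, and $\sigma$ has no pole on it. Lemma \ref{artin} yields a non-zero homomorphism $M_2\to M_1$. But the two indices lie in different classes. This proves the Claim, and shows that the orbit of $(\ell_i)_i$ has dimension at least $\sum(n_I-1)$.

\emph{The unipotent part.} The kernel $U$ of the map from $\Gamma$ to the Galois group $\Gamma_M$ of $M$ is a subgroup of the vector group $V^\vee$. The weights grade the category generated by $M$. They define a central cocharacter of $\Gamma_M$ that has weight $w/r_i$ on $V_i$, where $w=\prod r_i$. A maximal torus of $\Gamma$ maps isomorphically onto one of $\Gamma_M$, so the cocharacter lifts to $\Gamma$ over $F$. The lift splits $H_B(\tilde M)$ as $Fe\oplus V$. Conjugating by it and passing to the limit gives $\Gamma=U\rtimes\Gamma_M$. In particular $U$ is smooth.

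Over $\bar F$ the group $U$ is cut out by additive polynomials, which we may take homogeneous for the cocharacter. As the ranks are balanced, each of these is a power of a linear form. So $U$ is a linear subspace of $V^\vee$.

Its annihilator $V_0\subset V$ is a subrepresentation that lifts to $H_B(\tilde M)$. Since $V$ is semisimple, $V_0$ lies in the sum of the images of the relations. By \ref{relations} that sum is defined, in the part of $V$ belonging to $I$, by $\rho_I$ independent $E_I$-linear equations. These remain independent on $\bigoplus_{i\in I}\ell_i$. Hence the restrictions of $U(\mathbf{C}_\infty)$ to $\ell(\omega_x)$ form a space of dimension at least $\sum\rho_I$. So $U$ moves $\omega_x$ in at least $\sum\rho_I$ dimensions while fixing every $\ell_i$.
\end{proof}

\section{Heights and Degrees}\label{sec:heights}

\subsection{Sizes}

\begin{void}\label{size}
Let $Y$ be a normal projective variety, over $k$ or over an algebraically closed field, with a finite map to a projective space. We use this map to measure degrees. Let $K$ be the function field of $Y$.

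The \emph{size} of a finite collection of elements of $K[t]$ is the degree of the least effective divisor that bounds the poles of all their coefficients. For a non-zero vector $w$ over $K[t]$ put
\[ \hgt w=-\sum_P\deg P\cdot\min\ord_P(\text{coefficients of }w), \]
the sum running over prime divisors. The height is at most the size, with equality when some coefficient is $1$. It is invariant under $K^\times$, and Gauss's lemma gives $\hgt(aw)\ge\hgt w$ for non-zero $a\in K[t]$.

By Cramer's rule, a linear system of size $H$ in $R$ unknowns has a basis of solutions of size at most $RH$. The multiplicity of an effective divisor at a smooth geometric point is at most its degree, as one sees by cutting with a general linear space through the image point. So the order of a non-zero function at such a point is bounded in absolute value by its size. It also follows that
\begin{equation}\label{rr}
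\dim H^0(Y,\cO(\Delta))\le\deg Y\cdot(\deg\Delta+1)^{\dim Y}
\end{equation}
for $\Delta$ effective.

For a subvariety $Z\subset S$ we take for $Y$ the normalisation of its projective closure. The coordinates then have size at most $\deg Z$.
\end{void}

\begin{lemma}\label{stableheight}
Let $\Theta$ be an $R\times R$ matrix over $K[t]$, of size $H$ and with non-zero determinant. If $W\subset K(t)^R$ satisfies $\Theta\tau(W)\subset W$, then its Pl\"ucker vector $w$ has height at most $c_RH$, with $c_R$ depending only on $R$.
\end{lemma}

\begin{proof}
Let $\Theta_1$ be the relevant exterior power of $\Theta$. The vector $\adj(\Theta_1)w$ is proportional to the primitive vector $\tau(w)$, so it is a polynomial multiple of it. Hence $q\hgt w\le\hgt w+c_RH$.
\end{proof}

\subsection{Horizontal Transport}

\begin{void}\label{transport}
Let $\Omega$ be algebraically closed and $z\in S(\Omega)$. Let $z'$ be a lift of $z$ to a quotient of a power series ring $\Omega[[u]]$ in several variables, with maximal ideal $\mathfrak m$. Write $\theta$ and $\theta'$ for the values of the coordinate $\theta$ at $z$ and $z'$, and assume that $\theta$ is transcendental over $k$. Put
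\[ \Pi=\lim_h A_h(z')A_h(z)^{-1},\qquad \Pi'=\lim_h A'_h(z')A'_h(z)^{-1}. \]
The limits exist in the corresponding quotient of $\Omega(t)[[u]]$, and the $h$-th terms are correct modulo $\mathfrak m^{q^h}$. We have
\[ \Pi\equiv1\bmod\mathfrak m,\qquad \Pi\,\Phi(z)=\Phi(z')\,\tau(\Pi), \]
and likewise for $\Pi'$. The entries of $\Pi$ occur among those of $\Pi'$. Their coefficients have no finite poles outside $\theta,\theta^q,\theta^{q^2},\dots$, so $\tau(\Pi)$ and $\tau(\Pi')$ can be evaluated at $t=\theta$.

If $s(z')$ is a homomorphism $M\to M'$ at $z'$ with reduction $s(z)$, then
\begin{equation}\label{horizontal}
s(z')\,\Pi=\Pi'\,s(z).
\end{equation}
Indeed $sA_h=A'_h\tau^h(s)$, and $\tau^h(s(z'))\equiv\tau^h(s(z))$ modulo $\mathfrak m^{q^h}$.
\end{void}

\subsection{The Degree of $T$}

\begin{proposition}\label{degree}
At the generic point of any subvariety $Z\subset S$ we have $\deg T\le c\log(2\deg Z)$.
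\end{proposition}

\begin{proof}
Let $K=k(Z)$ and $\Omega=\bar K$, and let $K_1$ be as in Lemma \ref{field}. Normalise the projective closure of $Z$ in $K_1$ and extend scalars to $\Omega$. Let $Y$ be the component through the tautological point $z$. Then $\deg Y\le c\deg Z$, and $Y$ is smooth at $z$, with completed local ring $\Omega[[u]]$.

The projection to $Z$ is a lift $z'$ of $z$, defined over $K'=\Omega(Y)$, and all homomorphisms at $z$ extend to $z'$. Write $\ord$ for the $\mathfrak m$-adic valuation on the fraction field of $\Omega(t)[[u]]$, which contains $K'(t)$. View $\Pi'$ as a vector of length $R$, and let
\[ J=\{\lambda\in K'(t)^R:\langle\lambda,\Pi'\rangle=0\}. \]

\emph{Claim:} $J$ has a basis of polynomial vectors of degree at most $c\log(2\deg Z)$.

For any $\lambda$, the functional equation of $\Pi'$ gives
\begin{equation}\label{twistforms}
\det A'_i(z')\cdot\tau^i\langle\lambda,\Pi'\rangle=\langle\lambda_i,\Pi'\rangle .
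\end{equation}
Here $\lambda_i$ is $\tau^i(\lambda)$ times a non-singular polynomial matrix, which has size at most $c\deg Z$ for $i\le R$. Taking $i=1$ in Lemma \ref{stableheight}, we may scale the Pl\"ucker vector $w$ of $J$ to have size at most $c\deg Z$.

Assume that $j=\dim J>0$. Let $l$ be a positive integer, and put $m=2Rl$ and $B=m-l$. Consider the $\lambda\in K'[t]^R$ with
\[ \deg\lambda<B,\qquad \lambda\wedge w\equiv0\bmod t^m. \]
The congruence says that $\lambda\in(J\cap K'[t]^R)+t^mK'[t]^R$, and amounts to $m(R-j)$ conditions. The solutions thus form a $K'$-space of dimension at least
\[ BR-m(R-j)=m(j-\tfrac12)>B(j-1). \]
So they span at least $j$ dimensions over $K'(t)$. They have a $K'$-basis of size at most $cl\deg Z$. It is enough to show that each $\lambda$ in this basis lies in $J$, for a suitable $l\le c\log(2\deg Z)$.

Suppose that $f=\langle\lambda,\Pi'\rangle\ne0$. The vectors $\lambda_0,\dots,\lambda_R$ are dependent. By (\ref{twistforms}) there is a non-trivial relation $\sum_{i\le R}a_i\tau^i(f)=0$, with $a_i\in K'[t]$ of size at most $cl\deg Z$. Two of its non-zero terms have the same order, and $\ord\tau^i(f)=q^i\ord f$. Hence $|\ord f|\le cl\deg Z$. This bound persists when we multiply $\lambda$ by a local equation of its polar divisor, so we may assume that $\lambda$ is regular at $z$.

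Take $h\geq 0$ minimal with $q^h>\ord f$. Then
\[ f\equiv\langle\lambda,A'_h(z')A'_h(z)^{-1}\rangle\bmod\mathfrak m^{q^h}. \]
So some non-zero coefficient of the power series $f$ is a polynomial in $t$ of degree less than $B+ch$, divided by $\det A'_h(z)$. On the other hand, the congruence for $\lambda$ shows that $f$, multiplied by a suitable non-zero element of $\Omega[[u]]$, is divisible by $t^m$ in $\Omega[t]_{(t)}[[u]]$. As $t$ is prime in that ring, $t^m$ divides $f$. Hence $l<ch\le c\log(2l\deg Z)$. This is false when $l$ is a large enough multiple of $\log(2\deg Z)$, and the Claim follows.

Now let $T'$ be the space of $s\in N\otimes K'(t)$, with $N$ taken at $z$, for which $s'=\Pi's\Pi^{-1}$ has entries in $K'(t)$. The equation $s'\Pi=\Pi's$ says that certain fixed linear expressions in $(s,s')$ lie in $J$. By the Claim and Cramer's rule, $\deg T'\le c\log(2\deg Z)$. It remains to see that $T'=T\otimes K'(t)$.

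One inclusion is (\ref{horizontal}). For the other, note that $s\mapsto s'$ carries $\sigma$ at $z$ to $\sigma$ at $z'$. So $T'$ is stable, and isomorphic to a stable subspace at $z'$. There the matrix of $\sigma$ is good away from $\theta'$, which is transcendental over $\Omega$. By Lemma \ref{good}, $\sigma$ has no pole on $T'\cap(N\otimes K'[t])$. By Lemma \ref{artin}, $T'$ is spanned by homomorphisms over $\bar K'$. These are already defined over $\Omega$.
\end{proof}

\subsection{Inseparability}

\begin{void}\label{pbasis}
Let $Z\subset S$ have dimension $m+1$ and function field $K$. Write $\theta=\eta^Q$, where $Q$ is a power of $p$ and $\eta\in K\setminus K^p$. The differentials of the coordinates span those of $K$. So there are coordinates $y=(y_1,\dots,y_m)$ such that $\eta,y$ is a $p$-basis, and hence a separating transcendence basis, of $K$. If $\mu\ge Q$ is a power of $q$, the minimal polynomial of $\theta$ over $K^\mu(y)$ is $(t-\theta)^{\mu/Q}$.
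\end{void}

\begin{proposition}\label{insep}
If $Z$ is optimal then $Q\le c$.
\end{proposition}

\begin{proof}
Let $\Omega=\bar K$, let $z\in S(\Omega)$ be the generic point of $Z$, and let $z'$ be the universal point of the completed local ring of $S_\Omega$ at $z$. Put $P=\tau(\Pi)(\theta)$ and $P'=\tau(\Pi')(\theta)$. These are the actions on $M_\dR$ and $M'_\dR$ of a single point of $\GG$. Let $\Phi^*$ be the polynomial matrix $(t-\theta')\Phi(z')^{-1}$. Let $\mathcal{B}$ be the quotient of the completed local ring by the equations $\theta'=\theta$, $y(z')=y(z)$ and
\begin{equation}\label{hodge}
\Phi'(z')|_{t=\theta}\cdot P'\varepsilon P^{-1}\cdot\Phi^*|_{t=\theta}=0\qquad(\varepsilon\in T_\dR).
\end{equation}

\emph{One: $\mathcal B$ has length at least $Q$.} The homomorphisms at $z$ are defined over a separable extension of $K$, so they extend to the completion of $Z_\Omega$ at $z$. They satisfy (\ref{horizontal}) and $\Phi'\tau(s)\Phi^*=(t-\theta')s$. Hence (\ref{hodge}) holds on the subscheme of that completion where $\theta$ and $y$ are constant. By \ref{pbasis} this subscheme has length $Q$.

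\emph{Two: $\mathcal B$ has finite length.} Otherwise it has a non-constant point in a power series ring $\Omega[[u]]$ in one variable. Call this point $z'$. Let $s$ be a homomorphism at $z$, and put $s'=\Pi's\Pi^{-1}$. Then
\[ (t-\theta)s'=\Phi'(z')\,\tau(s')\,\Phi^*. \]
If the coefficients of $s'$ modulo $u^{q^h}$ are polynomials in $t$, then so are those of $\tau(s')$ modulo $u^{q^{h+1}}$. The right-hand side vanishes at $t=\theta$ by (\ref{hodge}). So the coefficients of $s'$ modulo $u^{q^{h+1}}$ are polynomials too, and by induction all of them are. Their degrees are bounded by Lemma \ref{bounded}, since $s'\equiv\sigma^h(s)$ modulo $u^{q^h}$, with $\sigma$ taken at $z'$.

Thus $s'$ is a homomorphism over $\Omega((u))$, and $T(z')_\dR\supset P'T(z)_\dR P^{-1}$. Lemma \ref{period} gives $\delta(z')\le\delta(z)$. The closure in $S$ of the image of $z'$ contains $Z$, so by optimality it equals $Z$. Then $z'$ defines an embedding of $K$ in $\Omega((u))$ that sends $\theta$ and $y$ into $\Omega$. As $K$ is algebraic over $k(\theta,y)$, the point $z'$ is constant, a contradiction.

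\emph{Three: the finite lengths are bounded.} There are finitely many choices for $y$ and for $\dim T$. For each choice, the ideal that defines $\mathcal B$ depends algebraically on the pair $(z,T_\dR)$. This pair ranges over the product of $S\otimes_{k[\theta]}k(\theta)$ and a Grassmannian, which is Noetherian. A local ring has length at least $l$ if and only if its quotient by $\mathfrak m^l$ does, and this is a closed condition on the pair. The resulting descending chain of closed sets becomes stationary.
\end{proof}

\section{Finiteness}\label{sec:fin}

Suppose that Theorem \ref{finite} is false. As $k$ is finite, there are only finitely many subvarieties of each degree. So there are optimal subvarieties $Z_\nu$ with $L_\nu=\log_q\deg Z_\nu\to\infty$.

Fix a non-principal ultrafilter. Limits are taken along it, statements are meant for almost all $\nu$, and we mostly drop the index $\nu$. Let $z$ be the generic point of $Z$. The numbers $\dim Z=m+1$, $\delta(Z)$ and $b=\dim T(z)$, and the choice of $y$, do not depend on $\nu$. By Proposition \ref{insep}, neither does $Q$.

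\subsection{Small Functions}

\begin{void}\label{small}
Call a sequence of numbers \emph{small} if it is at most $q^{o(L)}$. Among the sequences of subvarieties $X\supset Z$ of small degree, choose one of least dimension. Such sequences exist, since $S$ is one. Write $\dim X=m+1+d$. The degree of $Z$ is not small, so $d\ge1$, and optimality gives
\begin{equation}\label{optimal}
\delta(X)-\delta(Z)>d.
\end{equation}

By the minimality of $X$ there is an $\epsilon>0$ such that $Z$ lies in no divisor of $X$ of degree at most $q^{2\epsilon L}$.

In particular $X$ is smooth at $z$. Indeed, the cones over $X$ provide equations of degree at most $\deg X$ that define $X$ at its generic point. One of their Jacobian minors cuts out a divisor of degree at most $g(\deg X)^2$, which contains the singular locus. Consequently:
\begin{equation}\label{unit}
\text{every $f\in k(X)^\times$ of size at most $q^{2\epsilon L}$ is a unit at $z$.}
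\end{equation}

Let $\KK$ be the ultraproduct of the fields $k(Z)$. Let $\KK_0$ be the subfield of the ultraproduct of the $k(X)$ that consists of the sequences of small size. It contains the coordinates and is stable under $\tau$. By (\ref{unit}), evaluation at $z$ embeds $\KK_0$ in $\KK$.
\end{void}

\begin{lemma}\label{index}
If $\mu$ is a power of $q$ then $[\KK_0:\KK_0^\mu(y)]\le\mu^{d+1}$.
\end{lemma}

\begin{proof}
The $y_i$ are $p$-independent in $\KK$, so $[\KK_0^\mu(y):\KK_0^\mu]=\mu^m$. It therefore suffices to show that any $l=q^{\dim X}+1$ elements $f_i\in\KK_0$ are dependent over $\KK_0^q$.

Let $\Delta$ be an effective divisor of small degree that bounds their poles. Define $k$-vector spaces by $V_0=k$ and $V_{j+1}=\sum_if_i\tau(V_j)$. Then $V_j\subset H^0(\cO(q^j\Delta))$. By (\ref{rr}), the equality $\dim V_j=l^j$ fails for some $j\le c\log(2\deg X\cdot(\deg\Delta+1))$. So one of the earlier sums is not direct. This gives a non-trivial relation $\sum f_ig_i^q=0$ with the $g_i$ of size at most $q^j\deg\Delta$, which is small.
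\end{proof}

\subsection{Auxiliary Linear Forms}

Let $s\in\bigwedge^bN$ be the Pl\"ucker vector of $T(z)$. By Proposition \ref{degree} we have $\deg s\le c_1L$ for a constant $c_1$. The Pl\"ucker vector $v=\tau(s)(\theta)$ of $T(z)_\dR$ is a non-zero vector over $\KK$. Let $d_0$ be the transcendence degree over $\KK_0$ of the projective point $[v]$. The coordinates of $v^{\otimes D}$ then span a $\KK_0$-space of dimension $H(D)=O(D^{d_0})$.

\begin{proposition}\label{key}
For every $D\ge1$ there is a sequence of stable subspaces $W_D$ of $(\bigwedge^bN)^{\otimes D}(t)$, at the generic point of $X$, such that
\begin{itemize}
\item $(W_D)_\dR$ is defined over $\KK_0$;
\item $v^{\otimes D}\in(W_D)_\dR\otimes_{\KK_0}\KK$;
\item $\dim W_D=O(D^{d_0+d})$, with a constant independent of $D$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $D$. Constants $c_D$ may depend on $D$ but not on $\nu$. Let $R$ be the rank of $(\bigwedge^bN)^{\otimes D}$. Let $\Theta$ be its matrix of $\sigma$, multiplied by a power of $t-\theta$ so as to be polynomial. Put $\bs=s^{\otimes D}$. This vector is primitive and spans a stable line, so $\Theta(z)\tau(\bs)$ equals $\bs$ times a constant and a power of $t-\theta$.

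Let $\mu=q^a$ be the least power of $q$ with $a\ge1$ and $\mu\ge Q\max(2,4c_1D/\epsilon)$. Thus $\mu=O(D)$. Put
\[ \mu'=\mu/Q,\qquad \kappa=\lceil\epsilon L\rceil,\qquad B=\lfloor\kappa\mu'/2\rfloor . \]

\emph{One: vanishing at $\theta$.} Let $\Lambda$ be the space of row vectors $\lambda$ over $\KK_0[t]/(t-\theta)^{\mu'}$ with $\lambda\,\tau^a(\bs)\equiv0$ modulo $(t-\theta)^{\mu'}$.

\emph{Claim:} $\Lambda$ has codimension at most $H(D)\mu^{d+1}$ over $\KK_0$.

The matrices $\tau^i(\Theta)$ with $i\ge1$ are invertible at $\theta$. So the coordinates of $\tau^a(\bs)(\theta)$ also span $H(D)$ dimensions over $\KK_0$. Put $\mathbf F=\KK_0^\mu(y)$. By Lemma \ref{index}, the $\lambda\in\mathbf F[t]^R$ for which $\lambda\,\tau^a(\bs)$ vanishes at $\theta$ form a subspace of codimension at most $H(D)\mu^{d+1}$ over $\mathbf F$. For such a $\lambda$, the polynomial $\lambda\,\tau^a(\bs)$ has coefficients in $k(Z)^\mu(y)$. By \ref{pbasis} it is divisible by $(t-\theta)^{\mu'}$. Since $\mathbf F[t]^R$ spans $(\KK_0[t]/(t-\theta)^{\mu'})^R$ over $\KK_0$, the Claim follows.

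We thus obtain at most $H(D)\mu^{d+1}$ linear equations over $k(X)$, of small size, on the Taylor coefficients of $\lambda$ at $\theta$. Every $\lambda$ over $k(Z)$ that satisfies their specialisation at $z$ annihilates $\tau^a(\bs)$ modulo $(t-\theta)^{\mu'}$.

\emph{Two: vanishing at the twists of $\theta$.} For $0\le i<\kappa$ put
\[ \Theta_i=\tau^{a+i}(\Theta)\cdots\tau^{a+\kappa-1}(\Theta). \]
At $t=\theta^{q^i}$ this matrix is invertible, and $\Theta_i(z)\tau^{a+\kappa}(\bs)$ is a unit times $\tau^{a+i}(\bs)$.

Consider the $\lambda\in k(X)[t]^R$ of degree less than $B$ such that, for each $i$, the Taylor coefficients of $\lambda\adj(\Theta_i)$ at $\theta^{q^i}$ satisfy the $i$-th twist of the equations of Step One. These are at most $\kappa H(D)\mu^{d+1}$ conditions on $BR$ unknowns, and $B\ge\kappa\mu'/3$. So the solutions span a subspace of $k(X)(t)^R$ of codimension at most
\[ 3Q\,H(D)\mu^d=O(D^{d_0+d}). \]

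The poles of the coefficients of this system are bounded by $c_D\kappa q^\kappa\Delta$, where $\Delta$ has small degree. Hence there is a basis of solutions of size at most $q^{(\epsilon+o(1))L}$. By (\ref{unit}) its members can be specialised at $z$. For such a $\lambda$ the polynomial $\lambda(z)\tau^{a+\kappa}(\bs)$ vanishes to order $\mu'$ at the $\kappa$ distinct points $\theta^{q^i}$. Its degree is less than $B+Dc_1L<\kappa\mu'$, so it is zero.

Multiply these $\lambda$ by the adjugate of $\Theta\,\tau(\Theta)\cdots\tau^{a+\kappa-1}(\Theta)$. We obtain linear forms over $k(X)[t]$, of degree at most $c_D\kappa$ and size at most $q^{(\epsilon+o(1))L}$, whose specialisations annihilate $\bs$. Their common kernel $U$ has dimension $O(D^{d_0+d})$.

\emph{Three: passing to a stable subspace.} Write $\sigma^jU$ for the span of $\sigma^j(U)$, and put
\[ W_D=U\cap\sigma U\cap\dots\cap\sigma^RU. \]
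The partial intersections satisfy $U_{j+1}=U\cap\sigma U_j$, and they become stationary within $R$ steps. So $W_D\subset\sigma W_D$, and equality holds by dimension. Thus $W_D$ is stable.

Its annihilator is spanned by the forms $\tau^j(\lambda)\adj(\Theta\cdots\tau^{j-1}(\Theta))$, with $j\le R$ and $\lambda$ one of the forms just constructed. These obey bounds of the same shape, and their specialisations still annihilate $\bs$. Choose a basis among them and let $w'$ be its exterior product. Then $w'(z)\ne0$ by (\ref{unit}), and the contraction of $w'(z)$ with $\bs$ is zero.

Let $w$ be the Pl\"ucker vector of the annihilator, scaled so that one coefficient is $1$. It divides $w'$, so it has degree at most $c_D\kappa$. By Lemma \ref{stableheight} it has size at most $c_D\deg X$. Its non-zero coefficients are units at $z$, so $w(z)$ is proportional to $w'(z)$. Hence its contraction with $\bs$ is zero too.

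Finally apply $\tau$ and put $t=\theta$. The vector $\tau(w)(\theta)$ has size at most $c_D\kappa\deg X$, which is small. It is the Pl\"ucker vector of the annihilator of $(W_D)_\dR$, so that space is defined over $\KK_0$. Its contraction with $v^{\otimes D}$ vanishes, as required.
\end{proof}

\subsection{Comparing Dimensions}

\begin{proof}[Proof of Theorem \ref{finite}]
In the projective space of $\bigwedge^bN_\dR$ consider
\[ O=\{[w]:\ w^{\otimes D}\in(W_D)_\dR\ \text{ for all }D\ge1\}. \]
This closed set is defined over $\KK_0$ and contains $[v]$. Its Hilbert function is at most $\dim W_D$, so
\begin{equation}\label{upper}
\dim O\le d_0+d.
\end{equation}
Let $G$ be the identity component of the reduced stabiliser of $O$ in $\GG$. Let $\omega\in\cP(\KK_0)$ be the point given by the kernels of $\Phi(\theta)$ and $\Phi'(\theta)$.

First regard $\KK_0$ as a subfield of the ultraproduct of the $k(X)$. Finitely many values of $D$ suffice to define $O$, and for almost all $\nu$ they define a closed set $O_\nu$ over $k(X_\nu)$. Embed this field in $\mathbf{C}_\infty$. The $W_D$ are stable, so $O_\nu$ is preserved by the Galois group of the generic tuple on $X_\nu$. By Proposition \ref{orbit}, the orbit of $\omega$ under the stabiliser of $O_\nu$ has dimension at least $\delta(X)$. This is a first-order property, in algebraically closed fields, of the coefficients involved. So
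\[ \dim G\omega\ge\delta(X). \]

Now regard $\KK_0$ as a subfield of $\KK$, and work over an algebraic closure of $\KK$. Let $O_0\subset O$ be the smallest subvariety defined over $\bar\KK_0$ that contains $[v]$. It has dimension $d_0$. Mapping $\ell(\omega)$ into $\ell'(\omega)$ is a closed condition on a $b$-dimensional subspace of $N_\dR$. It is defined over $\KK_0$ and holds at $[v]$, so it holds on all of $O_0$.

Consider the action map $G\times O_0\to O$. Its fibre over $[v]$ is non-empty, and consists of the pairs $(\gamma,\gamma^{-1}[v])$ with $\gamma^{-1}[v]\in O_0$. For such a pair $\gamma\omega$ lies in $\cP(z)$, which has dimension $\delta(Z)$ by Lemma \ref{period}. The fibre therefore has dimension at most $\dim G-\dim G\omega+\delta(Z)$. It follows that
\[ \dim O\ge d_0+\delta(X)-\delta(Z). \]
Together with (\ref{upper}) this gives $\delta(X)-\delta(Z)\le d$, which contradicts (\ref{optimal}).
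\end{proof}

\end{document}
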